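\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cneg}{c^{\mathrm{neg}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\let\geq\geqslant
\let\leq\leqslant

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Unions of $L^p$-Embeddable Metric Spaces]{On Unions of Two $L^p$-Embeddable Metric Spaces}
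\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
K.\ Makarychev and Y.\ Makarychev proved that a union of two metric spaces which embed
bi-Lipschitzly into Hilbert space embeds there as well, and conjectured that this fails in $L^p$ for
every $p \notin \{2,\infty\}$. We prove the conjecture, with one piece isometric to a subset of $L^p$
and the other one embeddable with distortion $1+\eps$. For $p=1$, the largest distortion of such a
union with $N$ points is $(\ln N)^{1/2+o(1)}$, even if all metrics of negative type are allowed as
targets. For $p<2$ the proof rests on the matrix-valued Schoenberg theorem for Hadamard exponentials.
\end{abstract}

\maketitle

{\scriptsize{\tableofcontents}}

\section{Introduction} \label{s1}

We begin with the notions of distortion and negative type, and with three known theorems that
frame our problem. All $L^p$-spaces are real, and $L^p = L^p((0,1))$.

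\begin{definition} \label{d1.1}
Let $(X,d)$ be a metric space and $p \in [1,\infty)$. \\[1mm]
$(i)$ The {\bf $L^p$-distortion} $c_p(X) \in [1,\infty]$ is the infimum of all $D \geq 1$ for which
some $f \colon X \to L^p$ satisfies
\begin{equation}
d(u,v) \leq \|f(u)-f(v)\|_{L^p} \leq D \, d(u,v), \quad u,v \in X. \label{1.1}
\end{equation}
$(ii)$ A symmetric kernel $\psi \colon X \times X \to \bbR$ vanishing on the diagonal is
{\bf conditionally negative} if $\sum_{u,v} \alpha_u \alpha_v \psi(u,v) \leq 0$ for all finitely
supported $\alpha \colon X \to \bbR$ with $\sum_u \alpha_u = 0$. \\[1mm]
$(iii)$ A metric $\rho$ has {\bf $p$-negative type} if $\rho^p$ is conditionally negative. For $p=1$
one speaks of {\bf negative type}. \\[1mm]
$(iv)$ $\cneg_p(X)$ is the infimum of all $D \geq 1$ for which some metric $\rho$ on $X$ of
$p$-negative type satisfies $d \leq \rho \leq D \, d$.
\end{definition}

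\begin{theorem} [Schoenberg \cite{Sc38}] \label{t1.2} ${}$ \\
$(i)$ If $\psi$ is conditionally negative, then the kernels $e^{-t\psi}$, $t>0$, are positive
semidefinite, and $\psi(u,v) = \|f(u)-f(v)\|^2$ for some map $f$ into a Hilbert space. \\[1mm]
$(ii)$ For $p \in [1,2]$, the metric of $L^p$ has $p$-negative type. Hence, $\cneg_p(X) \leq c_p(X)$.
\end{theorem}

\begin{theorem} [Arora, Lee, and Naor \cite{ALN07}] \label{t1.3} ${}$ \\
There is a universal constant $C$ with the following property. If $\rho$ is a metric of negative type
on a set $X$ with at most $N$ points, $N \geq 16$, then there is a random nonempty subset
$S \subseteq X$ such that
\begin{equation}
\rho(u,v) \leq C (\ln N)^{1/2} (\ln \ln N) \big(\bbE \, |\rho(u,S)-\rho(v,S)|^2\big)^{1/2},
\quad u,v \in X.
\end{equation}
\end{theorem}

\begin{theorem} [K.\ Makarychev and Y.\ Makarychev \cite{MM16}] \label{t1.4} ${}$ \\
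If a metric space $X$ is the union of two subsets $A$ and $B$, then
\begin{equation}
c_2(X) \leq 7 c_2(A) c_2(B) + 2 [c_2(A) + c_2(B)].
\end{equation}
\end{theorem}

The {\it union problem} asks whether $c_p(A \cup B)$ is bounded in terms of $c_p(A)$ and $c_p(B)$
also for $p \neq 2$. It was conjectured in \cite{MM16} that the answer is negative for every
$p \in [1,\infty) \backslash \{2\}$. For $p=1$ the question was also raised by Naor and Rabani
\cite{NR17}, who suggested twisted unions of hypercubes as counterexamples. Ostrovskii and
Randrianantoanina \cite{OR22} showed that, under mild assumptions, such twisted unions do embed
into $L^1$ with bounded distortion. They also extended to all $p$ the lower bound $3$ of \cite{MM16}
for unions of two isometrically embeddable pieces. We know of no earlier lower bound that tends to
infinity while $c_p(A)$ and $c_p(B)$ stay bounded, for any $p$. Unions of many Euclidean pieces are
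studied in \cite{CMMV26}.

This paper proves the conjecture. For each $\eps \in (0,1]$ we construct metric spaces $X = A \cup B$
with $c_p(A) = 1$ and $c_p(B) \leq 1+\eps$ that have the following properties: \\[1mm]
\indent
$\bullet$ For $p \in [1,2)$, $X$ has at most $N$ points and
$c_p(X) \geq \cneg_p(X) \geq (\ln N)^{1/p-1/2-o(1)}$ (Theorem \ref{t4.1}). For $p=1$ the exponent
$1/2$ is optimal (Corollary \ref{c4.4}). \\[1mm]
\indent
$\bullet$ For $p \in (2,\infty)$, $X$ has at most $N$ points and
$c_p(X) \geq (\ln N)^{(p-2)^2/p^3 - o(1)}$ (Theorem \ref{t4.2}). \\[1mm]
\indent
$\bullet$ For every $p \in [1,\infty) \backslash \{2\}$ there is a countable example with
$c_p(X) = \infty$ (Corollary \ref{c4.3}).

\vspace*{1mm}

The guiding idea comes from Gesztesy and Pang \cite{GP17}. Their extension of Schoenberg's theorem
in effect treats a function $\bbR^n \to \bbC^{m \times m}$ as one kernel on $m$ parallel copies of
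$\bbR^n$, and exponentiates it entry by entry. Accordingly, our spaces consist of $m$ parallel tori.
After averaging, a metric of $p$-negative type on such a space yields a conditionally positive
semidefinite matrix-valued function. Its Hadamard exponential is positive semidefinite and, being
formed entrywise, still reflects the triangle inequality. The two facts together produce a Lipschitz
map into $\ell^1$. We glue $A$ to $B$ after shifting each shared torus by its own small vector, and the
Lipschitz map then solves an extension problem for these vectors which has no good solution. For
$p>2$ we keep the construction, but average the embedding itself.

Several other ingredients have known antecedents. Averaging of kernels over a group goes back at least to
\cite{AMM85}, and Fourier methods for nonembeddability were developed in \cite{KN06}. The proof of
Lemma \ref{l3.4} is a discrete form of the averaging argument of \cite{Li64}, \cite{JL84}, applied to
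a Kashin subspace \cite{Ka77}; see \cite{MM16a} for related lower bounds on extensions into $\ell^1$.
Lemma \ref{l3.5} is modeled on the hypercube examples in \cite{JLS86}, \cite{NR17}. The square function
argument in Proposition \ref{p2.7} is standard (cf.\ \cite{Do75}). In linear theory, extensions of
operators are related to extensions of isomorphisms in \cite{MP09}.

Section \ref{s2} extracts almost affine maps from embeddings of spaces with a torus action.
Section \ref{s3} describes the gluing and two obstructions to Lipschitz extension. These are combined
in Section \ref{s4}, which contains the main theorems. Appendix \ref{sA} supplies a sign matrix used
for $p<2$, and Appendix \ref{sB} proves the upper bound for $p=1$.

\smallskip

Our notation is as follows. We write $\|\cdot\|_p$ for the $\ell^p$-norm on $\bbR^n$, $e_j$ for the
standard basis vectors, and $|X|$ for the cardinality of $X$. The torus
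$\bbT^n = \bbR^n / 2\pi\bbZ^n$ carries its normalized Haar measure and the metric $\tau(y-y')$, where
\begin{equation}
\tau(y) = \bigg(\sum_{j=1}^n \big|e^{i y_j}-1\big|^p\bigg)^{1/p} \leq \|y\|_p, \quad y \in \bbR^n.
\end{equation}
Euclidean spaces embed isometrically into $L^p$ by means of Gaussian variables, and a countable
$\ell^p$-sum of copies of $L^p$ is isometric to $L^p$. In particular, $\bbT^n$ embeds isometrically into
$L^p$. Functions on $\bbT^n$ are identified with periodic functions on $\bbR^n$. For such a function
$b$, the supremum norm is $\|b\|_\infty$, the Fourier coefficients are $\widehat b(\xi)$,
$\xi \in \bbZ^n$, and $\|b\|_{\cA} = \sum_{\xi} |\widehat b(\xi)|$. The symbol $\kappa_p$ denotes positive
constants that depend only on $p$ and may change from line to line. The phrase ``$n$ large'' refers
to a threshold depending only on $p$.

\section{Metric Spaces with a Torus Action: An Application of the Hadamard Exponential} \label{s2}

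The goal of this section is to replace an embedding by a Lipschitz map that is almost affine on nearby
orbits, with the same linear part on all of them. We first state the results on matrix-valued functions
that we need.

\begin{definition} [{\cite[Definition~2.4]{GP17}}] \label{d2.1}
Let $F \colon \bbR^n \to \bbC^{m \times m}$ satisfy $F(-y) = F(y)^*$, and consider the inequality
\begin{equation}
\sum_{\mu,\nu} \sum_{a,b=1}^m \overline{\alpha_{\mu,a}} \, F(y_\mu-y_\nu)_{a,b} \, \alpha_{\nu,b} \geq 0
\label{2.1}
\end{equation}
for finite families $y_\mu \in \bbR^n$, $\alpha_{\mu,a} \in \bbC$. \\[1mm]
$(i)$ $F$ is {\bf positive semidefinite} if \eqref{2.1} always holds. \\[1mm]
$(ii)$ $F$ is {\bf conditionally positive semidefinite} if \eqref{2.1} holds whenever
$\sum_{\mu,a} \alpha_{\mu,a} = 0$. \\[1mm]
$(iii)$ The {\bf Hadamard exponential} $\exp_H(F)$ has the entries $\exp(F(y)_{a,b})$.
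\end{definition}

\begin{theorem} [{\cite[Theorem~2.6]{GP17}, \cite{Be66}}] \label{t2.2} ${}$ \\
$(i)$ If $F$ is conditionally positive semidefinite, then $\exp_H(F)$ is positive semidefinite. \\[1mm]
$(ii)$ If $\Gamma \colon \bbR^n \to \bbC^{m \times m}$ is bounded, continuous, and positive
semidefinite, then $\Gamma(y) = \int_{\bbR^n} e^{i (y \cdot \xi)} \, d\sigma(\xi)$ for a finite measure
$\sigma$ whose values are positive semidefinite matrices.
\end{theorem}

\begin{hypothesis} \label{h2.3}
Let $\bbT^n$ act freely and isometrically on a metric space $(X,d)$, written $(u,y) \mapsto u+y$, with
finitely many orbits, represented by $x_1,\dots,x_m$. Assume that
\begin{equation}
d(u+y,u) \leq 2 \tau(y), \quad d(x_1+y,x_1) = \tau(y), \quad u \in X, \; y \in \bbT^n. \label{2.2}
\end{equation}
Fix $L \in \bbN$, and put $\delta = 4\pi n/L$ and
\begin{equation}
X_L = \{x_a + y \, | \, 1 \leq a \leq m, \; y \in (2\pi/L) \bbZ^n\}.
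\end{equation}
\end{hypothesis}

Thus $|X_L| = m L^n$. Rounding down the coordinates of $y$ in $x_a+y$ to multiples of $2\pi/L$ defines
a map $q \colon X \to X_L$, and \eqref{2.2} gives
\begin{equation}
d(q(u),u) \leq \delta, \quad u \in X. \label{2.4}
\end{equation}

\begin{lemma} \label{l2.4}
Assume Hypothesis \ref{h2.3} with $p \in [1,2)$. Let $\rho$ be a metric of $p$-negative type on $X_L$
with $d \leq \rho \leq D \, d$, and put $\lambda = 2 D n^{-1/p}$. Then there are continuous functions
$\gamma_u \colon \bbT^n \to \bbR$, $u \in X$, with the following properties, where
$\gamma = \gamma_{x_1}$: \\[1mm]
$(i)$ $\gamma_{u+w}(y) = \gamma_u(y+w)$. \\[1mm]
$(ii)$ $\|\gamma_u\|_{\cA} \leq 1$. Moreover, $\widehat \gamma \geq 0$ and
$\sum_\xi \widehat\gamma(\xi) = \gamma(0) = 1$. \\[1mm]
$(iii)$ $\|\gamma_u - \gamma_v\|_\infty \leq \lambda [d(u,v) + 2\delta]$. \\[1mm]
$(iv)$ $\gamma(y) \leq e^{-1}$ whenever $\tau(y) \geq n^{1/p} + 2\delta$.
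\end{lemma}
\begin{proof}
Define
\begin{equation}
\overline\rho(u,v) = \bigg(\int_{\bbT^n} \rho(q(u+w),q(v+w))^p \, dw\bigg)^{1/p}, \quad u,v \in X.
\end{equation}
By Minkowski's inequality this is a $\bbT^n$-invariant pseudometric. Its $p$th power is conditionally
negative, and \eqref{2.4} implies
\begin{equation}
d(u,v) - 2\delta \leq \overline\rho(u,v) \leq D [d(u,v) + 2\delta]. \label{2.6}
\end{equation}
Put $F(y)_{a,b} = - \overline\rho(x_a+y,x_b)^p/n$. Each entry is a finite sum of convolutions of bounded
functions on $\bbT^n$, and hence is continuous. Since
\begin{equation}
F(y-y')_{a,b} = - \overline\rho(x_a+y,x_b+y')^p/n,
\end{equation}
$F$ is conditionally positive semidefinite. By Theorem \ref{t2.2}, $\Gamma = \exp_H(F)$ is the Fourier
transform of a measure $\sigma$ with positive semidefinite values. The identities
$\Gamma(2\pi e_j) = \Gamma(0)$ force $\tr(\sigma)$, and hence $\sigma$, to be concentrated on $\bbZ^n$.
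Thus the Fourier coefficients $\widehat\Gamma(\xi)$ are positive semidefinite matrices. Their sum
$\Gamma(0)$ has unit diagonal, so
\begin{equation}
\sum_{\xi} \big|\widehat\Gamma(\xi)_{a,b}\big|
\leq \sum_{\xi} \big[\widehat\Gamma(\xi)_{a,a} \widehat\Gamma(\xi)_{b,b}\big]^{1/2} \leq 1. \label{2.8}
\end{equation}

Now let $\gamma_u(y) = \exp(- \overline\rho(u+y,x_1)^p/n)$. Item $(i)$ is clear. Item $(ii)$ follows
because $\gamma_u$ is a translate of some entry $\Gamma_{a,1}$, and $\gamma = \Gamma_{1,1}$. The function
$r \mapsto \exp(-r^p/n)$ is $2n^{-1/p}$-Lipschitz on $[0,\infty)$, so $(iii)$ follows from the triangle
inequality for $\overline\rho$ and \eqref{2.6}. The lower bound in \eqref{2.6} gives $(iv)$.
\end{proof}

For $s>0$, let $\varphi_s(t) = s/[\pi(s^2+t^2)]$. For a bounded measurable function $b$ on $\bbT^n$
with values in a finite-dimensional normed space, the Poisson integral
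\begin{equation}
(P_s b)(y) = \int_{\bbR^n} b(y+w) \prod_{j=1}^n \varphi_s(w_j) \, d^n w
\end{equation}
is smooth, satisfies $\|P_s b\|_\infty \leq \|b\|_\infty$, and has Fourier coefficients
$e^{-s\|\xi\|_1} \widehat b(\xi)$.

\begin{lemma} \label{l2.5}
Let $s>0$. \\[1mm]
$(i)$ $\|\partial_j P_s b\|_\infty \leq s^{-1} \|b\|_\infty$ and
$\|\partial_j \partial_l P_s b\|_\infty \leq s^{-2} \|b\|_\infty$, $1 \leq j,l \leq n$. \\[1mm]
$(ii)$ $(P_s \tau)(0) \leq n (2s)^{1/2}$. \\[1mm]
$(iii)$ If $b$ is real-valued and $\|b\|_{\cA} < \infty$, then
\begin{equation}
s \, \|\nabla P_s b(0)\|_1 \leq T \big[\|b\|_\infty + 2 e^{-T} \|b\|_{\cA}\big], \quad T \geq 1.
\label{2.10}
\end{equation}
\end{lemma}
\begin{proof}
Item $(i)$ follows from $\int |\varphi_s'| = 2/(\pi s)$ and $\int |\varphi_s''| = 3^{3/2}/(2\pi s^2)$.
Item $(ii)$ follows from $\tau(y) \leq \sum_j |e^{iy_j}-1|$ and
$\int |e^{it}-1|^2 \varphi_s(t) \, dt = 2(1-e^{-s}) \leq 2s$.

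For $(iii)$, choose $\theta \in \{-1,1\}^n$ with $\theta \cdot \nabla P_s b(0) = \|\nabla P_s b(0)\|_1$
and write
\begin{equation}
(P_s b)(t\theta) = \sum_{\xi} e^{-s\|\xi\|_1} \widehat b(\xi) e^{it (\theta \cdot \xi)}
= h_1(t) + h_2(t),
\end{equation}
where $h_1$ collects the terms with $\|\xi\|_1 \leq T/s$. Since $r e^{-sr}$ decreases for $r \geq 1/s$,
\begin{equation}
\|h_2\|_\infty \leq e^{-T} \|b\|_{\cA}, \quad |h_2'(0)| \leq (T/s) e^{-T} \|b\|_{\cA}.
\end{equation}
The trigonometric polynomial $h_1$ has degree at most $T/s$. Bernstein's inequality therefore gives
$|h_1'(0)| \leq (T/s) \|h_1\|_\infty \leq (T/s) [\|b\|_\infty + \|h_2\|_\infty]$, and \eqref{2.10} follows.
\end{proof}

The point of \eqref{2.10} is that it bounds the $\ell^1$-norm of the gradient with no dependence on $n$.

\begin{proposition} \label{p2.6}
In the setting of Lemma \ref{l2.4}, suppose that $D \leq n^{1/p-1/2}$, $\delta \leq 1$, and $n$ is
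large. Then there are $\Psi \colon X \to \bbR^n$ and $H \in \bbR^{n \times n}$ such that for all
$u,v \in X$, $w \in \bbR^n$, and $T \geq 1$,
\begin{align}
& \tr(H) \geq 1/(8 \ln n), \label{2.13} \\
& \|\Psi(u)-\Psi(v)\|_1 \leq T \big[\lambda (d(u,v)+2\delta) + 4 e^{-T}\big], \label{2.14} \\
& \|\Psi(u+w)-\Psi(u)-Hw\|_\infty \leq n^2 \lambda \big[d(u,x_1) + 2\|w\|_p + 2\delta\big] \|w\|_1.
\label{2.15}
\end{align}
\end{proposition}
\begin{proof}
Let $g(s) = (P_s\gamma)(0) = \sum_\xi e^{-s\|\xi\|_1} \widehat\gamma(\xi)$. Lemma \ref{l2.4} gives
$1-\gamma(y) \leq \lambda [\tau(y)+2\delta]$, and $\lambda \leq 2n^{-1/2}$. Hence
Lemma \ref{l2.5}\,$(ii)$ implies
\begin{equation}
g(n^{-2}) \geq 1 - 8 n^{-1/2}.
\end{equation}
The mean of $|e^{it}-1|^p$ over $\bbT$ is at least $(4/\pi)^p > 1$. By the law of large numbers, the
measure of $\{y \in \bbT^n \, | \, \tau(y) \geq n^{1/p}+2\}$ tends to $1$ as $n \to \infty$. For large $n$,
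Lemma \ref{l2.4}\,$(iv)$ thus yields $\widehat\gamma(0) \leq 1/2$, and consequently
\begin{equation}
g(1) \leq \widehat\gamma(0) + e^{-1} [1-\widehat\gamma(0)] < 0.7.
\end{equation}
So $g(n^{-2}) - g(1) \geq 1/4$ for large $n$. As $\int_{n^{-2}}^1 ds/s = 2 \ln n$, we can fix
$s \in [n^{-2},1]$ with $-s g'(s) \geq 1/(8 \ln n)$. Define
\begin{equation}
\Psi(u) = - s \, \nabla P_s \gamma_u(0), \quad H = - s \Hess (P_s \gamma)(0).
\end{equation}
Since $\widehat\gamma \geq 0$, and $\|\xi\|_2^2 \geq \|\xi\|_1$ on $\bbZ^n$,
\begin{equation}
\tr(H) = s \sum_{\xi} \|\xi\|_2^2 \, e^{-s\|\xi\|_1} \widehat\gamma(\xi) \geq - s g'(s),
\end{equation}
which proves \eqref{2.13}. Inequality \eqref{2.14} is \eqref{2.10} for $b = \gamma_u-\gamma_v$, where
$\|b\|_{\cA} \leq 2$. Finally, Lemma \ref{l2.4}\,$(i)$ gives
\begin{equation}
\Psi(u+w)-\Psi(u)-Hw = - s \int_0^1 \Hess \big(P_s (\gamma_{u+tw}-\gamma)\big)(0) \, w \, dt.
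\end{equation}
Here $d(u+tw,x_1) \leq d(u,x_1) + 2\|w\|_p$, so \eqref{2.15} follows from Lemmas \ref{l2.4}\,$(iii)$
and \ref{l2.5}\,$(i)$.
\end{proof}

For $p>2$, the space $L^p$ does not have $p$-negative type, and we use the following substitute.

\begin{proposition} \label{p2.7}
Assume Hypothesis \ref{h2.3} with $p \in (2,\infty)$, $\delta \leq n^{-7}$, and $n$ large. Suppose
$f \colon X_L \to L^p$ satisfies \eqref{1.1} with $D \leq n$. Then there are $\Psi \colon X \to L^p$, a
point $x_* = x_1+y_*$, and a linear map $V \colon \bbR^n \to L^p$ such that for all $u,v \in X$ and
$w \in \bbR^n$,
\begin{align}
& \|Vw\|_{L^p} \leq 4D \|w\|_p, \quad
\big\|\max\nolimits_j |Ve_j|\big\|_{L^p} \geq \kappa_p \, n^{1/p} D^{-2/(p-2)}, \label{2.21} \\
& \|\Psi(u)-\Psi(v)\|_{L^p} \leq D [d(u,v)+2\delta], \label{2.22} \\
& \|\Psi(u+w)-\Psi(u)-Vw\|_{L^p} \leq n^5 D \big[d(u,x_*) + 2\|w\|_p + 2\delta\big] \|w\|_1.
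\label{2.23}
\end{align}
\end{proposition}
\begin{proof}
Put $s = n^{-5}$, $f_u(y) = f(q(u+y))$, and $\Psi(u) = (P_s f_u)(0)$, so that $\Psi(u+y) = (P_s f_u)(y)$.
By \eqref{2.4}, $\|f_u-f_v\|_\infty \leq D[d(u,v)+2\delta]$, which gives \eqref{2.22}.

For $u$ in the orbit of $x_1$, Lemma \ref{l2.5}\,$(ii)$ shows that
\begin{equation}
\|\Psi(u)-f(q(u))\|_{L^p} \leq D \big[n(2s)^{1/2} + 2\delta\big] \leq 4 n^{-1/2}.
\end{equation}
Since $d(u+\pi e_j,u) = 2$, one infers $\|\Psi(u+\pi e_j)-\Psi(u)\|_{L^p} \geq \pi/2$ for large $n$.
Writing this difference as an integral and averaging over the orbit yields
$\int_{\bbT^n} \|\partial_j P_s f_{x_1}(y)\|_{L^p} \, dy \geq 1/2$ for each $j$. By Jensen's inequality,
there is $y_*$ such that the vectors $v_j = \partial_j P_s f_{x_1}(y_*)$ satisfy
\begin{equation}
\sum_{j=1}^n \|v_j\|_{L^p}^p \geq 2^{-p} n. \label{2.25}
\end{equation}
Let $Ve_j = v_j$. Then
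\begin{equation}
\Psi(u+w)-\Psi(u)-Vw = \sum_{j=1}^n w_j \int_0^1 \partial_j P_s (f_{u+tw}-f_{x_*})(0) \, dt,
\end{equation}
and Lemma \ref{l2.5}\,$(i)$ implies \eqref{2.23}. Taking $u = x_*$ and $\|w\|_p = \delta$, one obtains from
\eqref{2.22} and \eqref{2.23} that $\|Vw\|_{L^p} \leq 3D\delta + 4n^6 D \delta^2 \leq 4D\delta$. This is the first
inequality in \eqref{2.21}.

For the second one, let $v_* = \max_j |v_j|$ and $Q = \big(\sum_j v_j^2\big)^{1/2}$. With $\theta$ uniform
in $\{-1,1\}^n$ one has $\|Q\|_{L^p}^p \leq \bbE \|V\theta\|_{L^p}^p \leq (4D)^p n$, because $p \geq 2$.
Since $\sum_j |v_j|^p \leq v_*^{p-2} Q^2$, H\"older's inequality and \eqref{2.25} give
\begin{equation}
2^{-p} n \leq \|v_*\|_{L^p}^{p-2} (4D)^2 n^{2/p},
\end{equation}
as required.
\end{proof}

\section{Preliminaries on Sheared Unions and Lipschitz Extensions} \label{s3}

We now build spaces that satisfy Hypothesis \ref{h2.3} and encode a given extension problem.

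\begin{definition} \label{d3.1}
Let $p \in [1,\infty)$ and $\eps \in (0,1]$. Let $(M,d_M)$ be a finite metric space isometric to a subset
of $L^p$, let $o \in Z \subseteq M$, and let $K \colon Z \to \bbR^n$ satisfy
\begin{equation}
K(o) = 0, \quad \|K(z)-K(z')\|_p \leq (\eps/3) \, d_M(z,z'), \quad z,z' \in Z. \label{3.1}
\end{equation}
Equip $Y = M \times \bbT^n$ with the metric
\begin{equation}
d_Y((x,y),(x',y')) = \big[d_M(x,x')^p + \tau(y-y')^p\big]^{1/p}.
\end{equation}
Take two copies $A = \iota_A(Y)$ and $B = \iota_B(Y)$, with metrics $d_A = d_Y$ and
$d_B = (1+\eps/3) d_Y$, and identify
\begin{equation}
\iota_A(z,y) = \iota_B(z,y+K(z)), \quad z \in Z, \; y \in \bbT^n. \label{3.3}
\end{equation}
The {\bf sheared union} is the resulting set $X = A \cup B$. The distance $d(u,v)$ is the infimum of
the lengths of finite chains from $u$ to $v$, each step of which either lies in $A$ and is measured
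by $d_A$, or lies in $B$ and is measured by $d_B$.
\end{definition}

\begin{lemma} \label{l3.2}
The sheared union is a metric space, and
\begin{equation}
d = d_A \, \text{ on } A, \quad (1+\eps)^{-1} d_B \leq d \leq d_B \, \text{ on } B. \label{3.4}
\end{equation}
In particular, $A$ embeds isometrically into $L^p$ and $c_p(B) \leq 1+\eps$. Translation in the variable
$y$ satisfies Hypothesis \ref{h2.3}, with $m \leq 2|M|$ and $x_1 = \iota_A(o,0) = \iota_B(o,0)$.
\end{lemma}
\begin{proof}
By \eqref{3.1}, the two mutually inverse maps $(z,y) \mapsto (z,y \pm K(z))$ are $(1+\eps/3)$-Lipschitz
on $Z \times \bbT^n$ with respect to $d_Y$. Hence, on $A \cap B$,
\begin{equation}
d_A \leq d_B \leq (1+\eps/3)^2 d_A \leq (1+\eps) d_A. \label{3.5}
\end{equation}
In a chain with endpoints in $A$, every maximal run of $B$-steps begins and ends in $A \cap B$.
By \eqref{3.5}, replacing the run by one $A$-step does not increase the length. Likewise, in a chain with
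endpoints in $B$, every maximal run of $A$-steps can be replaced by one $B$-step at the cost of a factor
$1+\eps$. This proves \eqref{3.4}. A chain from $A \backslash B$ to $B \backslash A$ must visit
$A \cap B$, so its length is at least the smallest positive distance in $M$. Thus $d$ is a metric.

Translations respect \eqref{3.3} and preserve the lengths of chains, and \eqref{2.2} follows from
\eqref{3.4}. Finally, $Y$ embeds isometrically into $L^p$ because $M$ and $\bbT^n$ do.
\end{proof}

For $p<2$, the shift $K$ will be a multiple of the inverse of the following embedding. The result is
well known (cf.\ \cite{Ka77}, \cite{Sc81}); a proof with these constants is given in Appendix \ref{sA}.

\begin{lemma} \label{l3.3}
Let $n \in \bbN$ and $k = 256n$. There is $W \in \{-1,1\}^{k \times n}$ such that
\begin{equation}
\|W\zeta\|_p \geq 4^{-1} n^{1/2} \|\zeta\|_p, \quad \zeta \in \bbR^n, \; p \in [1,2]. \label{3.6}
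\end{equation}
\end{lemma}

\begin{lemma} \label{l3.4}
Let $k \geq n \geq 2$, $W \in \{-1,1\}^{k \times n}$, and
$M = \{x \in \bbZ^k \, | \, \|x\|_\infty \leq 3k^4\}$. Suppose that $\Phi \colon M \to \bbR^n$,
$G \in \bbR^{n \times n}$, and $\Lambda > 0$ satisfy
\begin{align}
& \|\Phi(x)-\Phi(x')\|_1 \leq \Lambda \, \text{ for all } x,x' \in M \text{ with } \|x-x'\|_1 = 1,
\label{3.7} \\
& \|\Phi(W\zeta) - G\zeta\|_\infty \leq \Lambda \, \text{ for all } \zeta \in \bbZ^n
\text{ with } W\zeta \in M. \label{3.8}
\end{align}
Then $\tr(G) \leq 7k\Lambda$.
\end{lemma}
\begin{proof}
Let $\zeta$ and $u$ be independent and uniformly distributed in $\{0,\dots,k^3-1\}^n$ and
$\{0,\dots,k^2-1\}^k$, respectively, and put $x = W\zeta+u$. All arguments of $\Phi$ below have
$\ell^\infty$-norm at most $k^4+k^2+2$, and hence lie in $M$. Define
\begin{equation}
S_l(v) = \bbE [\Phi(x+v+e_l)-\Phi(x+v)], \quad v \in \{-1,0,1\}^k, \; 1 \leq l \leq k.
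\end{equation}
The laws of $u$ and $u+v$ are at $\ell^1$-distance at most $2/k$. Thus, by \eqref{3.7},
\begin{equation}
\|S_l(0)\|_1 \leq \Lambda, \quad \|S_l(v)-S_l(0)\|_1 \leq 2\Lambda/k.
\end{equation}
Fix $j \in \{1,\dots,n\}$ and let $E_j = \bbE[\Phi(x+We_j)-\Phi(x)]$. Move from $x$ to $x+We_j$ by changing
one coordinate at a time. The $l$th step contributes $W_{l,j} S_l(v)$ for some $v \in \{-1,0,1\}^k$, so
\begin{equation}
\bigg\|E_j - \sum_{l=1}^k W_{l,j} S_l(0)\bigg\|_1 \leq 2\Lambda. \label{3.11}
\end{equation}
On the other hand, the average over $\zeta_j$ telescopes:
\begin{equation}
E_j = k^{-3} \, \bbE \big[\Phi(W\zeta^+ + u) - \Phi(W\zeta^- + u)\big],
\end{equation}
where $\zeta^+$ and $\zeta^-$ arise from $\zeta$ by replacing $\zeta_j$ with $k^3$ and $0$, respectively.
Since $\|u\|_1 \leq k^3$, \eqref{3.7} and \eqref{3.8} imply
\begin{equation}
\|E_j - Ge_j\|_\infty \leq k^{-3} (2k^3\Lambda + 2\Lambda) \leq 4\Lambda. \label{3.13}
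\end{equation}
The $j$th coordinates in \eqref{3.11} and \eqref{3.13} give
$G_{j,j} \leq \sum_l |S_l(0)_j| + 6\Lambda$. Summing over $j$ yields
$\tr(G) \leq k\Lambda + 6n\Lambda \leq 7k\Lambda$.
\end{proof}

For $p>2$ we use the cube $\{-1,1\}^n$, with Hamming distance $h(x,x')$.

\begin{lemma} \label{l3.5}
Let $p \in (2,\infty)$, $r = n^{2/p}$, $R = r^{1/p}$, and $a_p = (2^{2/p}-1)^{1/2}$, and put
\begin{equation}
\omega(t) = \big[(r+t)^{2/p} - r^{2/p}\big]^{1/2}, \quad t \geq 0.
\end{equation}
$(i)$ $\omega \circ h$ is a Euclidean metric on $\{-1,1\}^n$, and
\begin{equation}
\omega(1) \leq R n^{-1/p}, \quad \omega(t) \leq t^{1/p} \, \text{ for } t \geq 0, \quad
\omega(t) \geq a_p t^{1/p} \, \text{ for } t \geq r. \label{3.15}
\end{equation}
$(ii)$ Suppose that $\Phi \colon \{-1,1\}^n \to L^p$, $v_0,\dots,v_n \in L^p$, and $\Lambda>0$ satisfy
\begin{align}
& \|\Phi(x)-\Phi(x')\|_{L^p} \leq \Lambda n^{-1/p} \, \text{ whenever } h(x,x') = 1, \label{3.16} \\
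& \bigg\|\Phi(x) - v_0 - \sum_{j=1}^n x_j v_j\bigg\|_{L^p} \leq \Lambda \, \text{ for all } x. \label{3.17}
\end{align}
Then $\|\max_{1 \leq j \leq n} |v_j|\|_{L^p} \leq 2\Lambda$.
\end{lemma}
\begin{proof}
$(i)$ With a constant $C_p>0$,
\begin{equation}
\omega(t)^2 = C_p \int_0^\infty \big(1-e^{-st}\big) e^{-sr} s^{-1-2/p} \, ds.
\end{equation}
The kernel $h(x,x') = \|x-x'\|_2^2/4$ is conditionally negative. By Theorem \ref{t1.2}\,$(i)$, so are
$1-e^{-sh}$ and $(\omega \circ h)^2$, and hence $\omega \circ h$ is Euclidean. The first two inequalities
in \eqref{3.15} follow from concavity of $t \mapsto t^{2/p}$. The third one holds because
$(r+t)^{2/p}-r^{2/p}$ decreases in $r$.

$(ii)$ Let $x$ be uniform in the cube, let $\Theta(x)$ be the function inside the norm in \eqref{3.17},
and put $\Phi_j = \bbE[x_j \Phi(x)]$. Then $\|\Phi_j\|_{L^p} \leq \Lambda n^{-1/p}$ by \eqref{3.16}, and
$v_j = \Phi_j - \bbE[x_j \Theta(x)]$. Thus, almost everywhere,
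\begin{equation}
\max_{1 \leq j \leq n} |v_j| \leq \bigg(\sum_{j=1}^n |\Phi_j|^p\bigg)^{1/p} + \bbE \, |\Theta(x)|,
\end{equation}
and both terms on the right have $L^p$-norm at most $\Lambda$.
\end{proof}

\section{Unions That Do Not Embed into $L^p$} \label{s4}

We can now prove the main theorems. In both proofs, the difference between the values of $\Psi$ on the
two copies of $M$ is a Lipschitz map on $M$. By \eqref{3.3}, it nearly extends a linear image of $K$.

\begin{theorem} \label{t4.1}
Let $p \in [1,2)$ and $\eps \in (0,1]$. For all sufficiently large $N$ there is a metric space
$X = A \cup B$ with at most $N$ points such that $A$ embeds isometrically into $L^p$,
$c_p(B) \leq 1+\eps$, and
\begin{equation}
c_p(X) \geq \cneg_p(X) \geq \kappa_p \, \eps \, \frac{(\ln N)^{1/p-1/2}}{(\ln \ln N)^{1/p+3/2}}.
\label{4.1}
\end{equation}
\end{theorem}
\begin{proof}
Let $n$ be large, take $k = 256n$ and $W$ from Lemma \ref{l3.3}, and take $M$ from Lemma \ref{l3.4}. Put
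\begin{equation}
\eta = k^{-14}, \quad \beta = \eps \eta n^{1/2}/12, \quad L = k^{16},
\end{equation}
and
\begin{equation}
d_M(x,x') = \eta \|x-x'\|_p, \quad Z = M \cap W\bbZ^n, \quad o = 0, \quad K(W\zeta) = \beta \zeta.
\end{equation}
By \eqref{3.6}, $K$ is well defined and satisfies \eqref{3.1}. Form the sheared union and its finite
subset $X_L$, and note that $\delta \leq \eta$. By Lemma \ref{l3.2}, the two sets $A \cap X_L$ and
$B \cap X_L$ embed as required. We claim that
\begin{equation}
\cneg_p(X_L) \geq \kappa_p \, \eps \, n^{1/p-1/2} (\ln n)^{-2}. \label{4.4}
\end{equation}

Let $\rho$ be a metric of $p$-negative type on $X_L$ with $d \leq \rho \leq D \, d$. We may assume that
$D \leq n^{1/p-1/2}$. Take $\Psi$ and $H$ from Proposition \ref{p2.6}, and define
\begin{equation}
\Phi(x) = \Psi(\iota_A(x,0)) - \Psi(\iota_B(x,0)), \quad x \in M.
\end{equation}
Let $T = 15 \ln k$. Since $\lambda = 2Dn^{-1/p} \geq 1/k$, one has $e^{-T} = \eta/k \leq \lambda\eta$.
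If $\|x-x'\|_1 = 1$, then the corresponding points in either copy are at distance at most $2\eta$.
Hence \eqref{2.14} shows that \eqref{3.7} holds with
\begin{equation}
\Lambda = 16 T \lambda \eta.
\end{equation}

Next, let $z \in Z$ and $u = \iota_B(z,0)$. By \eqref{3.3}, $\Phi(z) = \Psi(u+K(z))-\Psi(u)$. The diameter
of $M$ is at most $\Delta = 6k^5\eta$, so $d(u,x_1) \leq 2\Delta$, $\|K(z)\|_p \leq \Delta$, and
$\|K(z)\|_1 \leq n\Delta$. Therefore \eqref{2.15} gives
\begin{equation}
\|\Phi(z) - HK(z)\|_\infty \leq 6n^3 \lambda \Delta^2 = 216 n^3 k^{-4} \lambda\eta \leq \Lambda.
\end{equation}
This is \eqref{3.8} with $G = \beta H$. Lemma \ref{l3.4} and \eqref{2.13} now yield
\begin{equation}
\frac{\eps \eta n^{1/2}}{96 \ln n} \leq \beta \tr(H) \leq 7k\Lambda = 224 \, k T D n^{-1/p} \eta,
\end{equation}
which proves \eqref{4.4}.

Finally, $|X_L| \leq 2 (7k^4)^k k^{16n} \leq \exp(Cn \ln n)$ with a universal $C \geq 1$. Choosing $n$ as
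the integer part of $\ln N/(C \ln \ln N)$ ensures $|X_L| \leq N$ and turns \eqref{4.4} into the second
inequality in \eqref{4.1}, for the space $X_L$. The first one is Theorem \ref{t1.2}\,$(ii)$.
\end{proof}

\begin{theorem} \label{t4.2}
Let $p \in (2,\infty)$ and $\eps \in (0,1]$. For all sufficiently large $N$ there is a metric space
$X = A \cup B$ with at most $N$ points such that $A$ embeds isometrically into $L^p$,
$c_p(B) \leq 1+\eps$, and
\begin{equation}
c_p(X) \geq \kappa_p \, \eps \bigg(\frac{\ln N}{\ln \ln N}\bigg)^{(p-2)^2/p^3}.
\end{equation}
\end{theorem}
\begin{proof}
Let $n$ be large and use the notation of Lemma \ref{l3.5}. Put
\begin{equation}
\eta = n^{-9}, \quad \beta = \eps a_p \eta/6, \quad L = n^{12}, \quad M = \{-1,1\}^n, \quad
d_M = \eta \, \omega \circ h.
\end{equation}
Let $Z \subseteq M$ be maximal subject to $h(z,z') \geq r$ for distinct $z,z' \in Z$. Pick $o \in Z$ and let
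$K(z) = \beta (z-o)$. Since $\|z-z'\|_p = 2h(z,z')^{1/p}$, \eqref{3.15} implies \eqref{3.1}. Form the
sheared union and its subset $X_L$, and note that $\delta \leq \eta/n$. As
$|X_L| \leq 2^{n+1} n^{12n}$, it suffices, as in the preceding proof, to show that
\begin{equation}
c_p(X_L) \geq \kappa_p \, \eps \, n^{(p-2)^2/p^3}. \label{4.11}
\end{equation}

Suppose $f \colon X_L \to L^p$ satisfies \eqref{1.1}. We may assume that $D \leq n$. Take $\Psi$, $y_*$,
and $V$ from Proposition \ref{p2.7}, and define
\begin{equation}
\Phi(x) = \Psi(\iota_A(x,y_*)) - \Psi(\iota_B(x,y_*)), \quad x \in M.
\end{equation}
By \eqref{2.22}, $\|\Phi(x)-\Phi(x')\|_{L^p} \leq D[3 d_M(x,x') + 4\delta]$. Thus \eqref{3.15} gives
\begin{equation}
\|\Phi(x)-\Phi(x')\|_{L^p} \leq \begin{cases} 7D\eta R n^{-1/p}, & h(x,x') = 1, \\
7D\eta R, & h(x,x') \leq r. \end{cases} \label{4.13}
\end{equation}
The diameter of $M$ is at most $\eta n$. For $z \in Z$, apply \eqref{2.23} with $u = \iota_B(z,y_*)$ and
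$w = K(z)$. In view of \eqref{3.3}, this yields
\begin{equation}
\|\Phi(z)-VK(z)\|_{L^p} \leq 6n^8 D \eta^2 \leq D\eta. \label{4.14}
\end{equation}
By maximality of $Z$, each $x \in M$ has some $z \in Z$ with $h(x,z) \leq r$. For this $z$, \eqref{2.21} gives
$\beta \|V(x-z)\|_{L^p} \leq 8\beta DR \leq 2D\eta R$. Together with \eqref{4.13} and \eqref{4.14},
\begin{equation}
\|\Phi(x) - \beta V(x-o)\|_{L^p} \leq 10 D\eta R, \quad x \in M.
\end{equation}
Hence Lemma \ref{l3.5}\,$(ii)$ applies with $\Lambda = 10D\eta R$, $v_0 = -\beta Vo$, and $v_j = \beta Ve_j$.
Using \eqref{2.21} and $R = n^{2/p^2}$, one obtains
\begin{equation}
\kappa_p \, \beta \, n^{1/p} D^{-2/(p-2)} \leq 20 D \eta \, n^{2/p^2}.
\end{equation}
Thus $D^{p/(p-2)} \geq \kappa_p \, \eps \, n^{(p-2)/p^2}$. Since $\eps^{(p-2)/p} \geq \eps$, this proves
\eqref{4.11}.
\end{proof}

\begin{corollary} \label{c4.3}
Let $p \in [1,\infty)$ and $\eps \in (0,1]$. Then conditions $(i)$--$(iii)$ are equivalent: \\[1mm]
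$(i)$ $p=2$. \\[1mm]
$(ii)$ Every metric space $X = A \cup B$ with $c_p(A), c_p(B) < \infty$ satisfies $c_p(X) < \infty$. \\[1mm]
$(iii)$ Every countable metric space $X = A \cup B$ with $c_p(A) = 1$ and $c_p(B) \leq 1+\eps$ satisfies
$c_p(X) < \infty$.
\end{corollary}
\begin{proof}
Theorem \ref{t1.4} shows that $(i)$ implies $(ii)$, and $(iii)$ is a special case of $(ii)$. Let $p \neq 2$.
The preceding proofs provide finite spaces $X^\nu = A^\nu \cup B^\nu$, $\nu \in \bbN$, with
$c_p(X^\nu) \to \infty$ and with base points $x_1^\nu \in A^\nu \cap B^\nu$. Let $X$ consist of the sequences
$(u_\nu) \in \prod_\nu X^\nu$ such that $u_\nu \neq x_1^\nu$ for at most one $\nu$, with the metric
$\big(\sum_\nu d(u_\nu,v_\nu)^p\big)^{1/p}$. Then $X$ is the union of $A = X \cap \prod_\nu A^\nu$ and
$B = X \cap \prod_\nu B^\nu$. Taking $\ell^p$-sums of embeddings that send the base points to $0$ gives
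$c_p(A) = 1$ and $c_p(B) \leq 1+\eps$. Since $X$ contains an isometric copy of each $X^\nu$, $(iii)$ fails.
\end{proof}

\begin{corollary} \label{c4.4}
Let $U(N)$ be the supremum of $c_1(X)$ over all metric spaces $X = A \cup B$ with at most $N$ points and
$c_1(A), c_1(B) \leq 2$. There are universal constants $\kappa, C > 0$ such that for all sufficiently large $N$,
\begin{equation}
\kappa \, \frac{(\ln N)^{1/2}}{(\ln \ln N)^{5/2}} \leq U(N) \leq C (\ln N)^{1/2} \ln \ln N. \label{4.17}
\end{equation}
The same bounds hold if $c_1(X)$ is replaced by $\cneg_1(X)$.
\end{corollary}
\begin{proof}
The lower bound is Theorem \ref{t4.1} with $p = \eps = 1$. Appendix \ref{sB} proves the upper bound
for $c_2(X)$, and $\cneg_1(X) \leq c_1(X) \leq c_2(X)$.
\end{proof}

\begin{remark} \label{r4.5}
$(i)$ Let $(X,d)$ be as in Theorem \ref{t4.1} with $p = \eps = 1$. Theorems \ref{t1.2} and \ref{t1.4} give
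$c_2(X,d^{1/2}) < 15$. Thus $d$ is within a constant factor of a conditionally negative kernel, while every
{\it metric} of negative type distorts it by $(\ln N)^{1/2-o(1)}$. The existence of such a gap, with a
smaller power of $\ln N$, is due to Lee and Moharrami \cite{LM10}. In our proof the triangle inequality enters
through Lemma \ref{l2.4}\,$(iii)$. \\
$(ii)$ Our bounds degenerate as $\eps \downarrow 0$. They do not decide whether the distortion can be
unbounded when both pieces embed exactly isometrically. We also make no claim that the exponents are
optimal for $p>1$. \hfill $\diamond$
\end{remark}

\appendix
\section{A Sign Matrix} \label{sA}

Here we prove Lemma \ref{l3.3}. Let the rows $W_1,\dots,W_k$ of $W$ be independent and uniform in
$\{-1,1\}^n$. If $\|\zeta\|_2 = 1$, then $W_1 \cdot \zeta$ has second moment $1$ and fourth moment at most
$3$, so H\"older's inequality gives $\bbE |W_1 \cdot \zeta| \geq 3^{-1/2}$. Symmetrization and the contraction
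principle \cite[Lemma~6.3 and Theorem~4.12]{LT91}, each of which costs a factor $2$, yield
\begin{equation}
\bbE \sup_{\|\zeta\|_2 = 1} \bigg|\frac{\|W\zeta\|_1}{k} - \bbE |W_1 \cdot \zeta|\bigg|
\leq \frac{4}{k} \, \bbE \bigg\|\sum_{l=1}^k W_l\bigg\|_2 \leq 4 (n/k)^{1/2} = \frac{1}{4}.
\end{equation}
Since $3^{-1/2} > 1/2$, some realization satisfies $\|W\zeta\|_1 \geq k\|\zeta\|_2/4$ for all
$\zeta \in \bbR^n$. For $p \in [1,2]$ it follows that
\begin{equation}
\|W\zeta\|_p \geq k^{1/p-1} \|W\zeta\|_1 \geq 4^{-1} n^{1/p} \|\zeta\|_2 \geq 4^{-1} n^{1/2} \|\zeta\|_p.
\end{equation}

\section{The Upper Bound in \eqref{4.17}} \label{sB}

Let $X = A \cup B$ have at most $N$ points, with $A$, $B$ nonempty and $c_1(A), c_1(B) \leq 2$. By
Theorem \ref{t1.2}\,$(ii)$, there is a metric $\rho$ of negative type on $A$ with $d/3 \leq \rho \leq d$.
Let $S \subseteq A$ be the random set of Theorem \ref{t1.3}. Each function $\rho(\cdot,S)$ is $1$-Lipschitz on
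$(A,d)$, and
\begin{equation}
u \mapsto \min_{a \in A} \, [\rho(a,S) + d(a,u)], \quad u \in X,
\end{equation}
is a $1$-Lipschitz extension of it. Regarding this as a function of $S$, one obtains a $1$-Lipschitz map
$f_A$ from $X$ into a Hilbert space such that
\begin{equation}
d(a,a') \leq E \, \|f_A(a)-f_A(a')\|, \quad a,a' \in A,
\end{equation}
where $E = 3C (\ln N)^{1/2} \ln \ln N \geq 1$. Define $f_B$ in the same way, and consider the orthogonal sum
$f = (f_A, f_B, d(\cdot,A))$, which is $3^{1/2}$-Lipschitz. It remains to treat pairs $a \in A$, $b \in B$.
Choose $a' \in A$ with $d(a',b) = d(b,A) =: t$. Then $t \leq \|f(a)-f(b)\|$, and hence
\begin{equation}
d(a,b) \leq d(a,a') + t \leq E \big[\|f_A(a)-f_A(b)\| + t\big] + t \leq 3E \, \|f(a)-f(b)\|.
\end{equation}
Thus $c_2(X) \leq 3^{3/2} E$.

\end{document}
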